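\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\E}{\mathbb{E}}

\title{Minimizing volume entropy of Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  A Euclidean building with a cocompact lattice carries many invariant
  piecewise Riemannian metrics. We prove that, for thick regular
  buildings of any dimension, the symmetric flat metric is the only one
  of these that minimizes the volume entropy at fixed covolume. This
  solves the non-archimedean form of the minimal entropy problem in
  every rank; it was previously known for trees. The proof averages
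  over random apartments and over the Weyl group, and identifies the
  minimizer by strict convexity.
\end{abstract}

\tableofcontents

\section{Introduction}

Choose a point in the universal cover of a compact space and measure
the ball of radius $R$ around it. The exponential rate at which its
volume grows with $R$ is the {\em volume entropy}. Enlarging the metric
lowers this rate, so two metrics should be compared only when they give
the compact space the same volume. One can then ask which metric grows
most slowly.

For locally symmetric manifolds of noncompact type this is the {\em
  minimal entropy problem} of Katok and Gromov \cite{Kat,Gro}, and the
expected answer is a locally symmetric metric. Katok proved this for
surfaces, and Besson, Courtois and Gallot \cite{BCG} proved it in rank
one. The inequality for products of rank one spaces was obtained by
Connell and Farb \cite{CF} and, for hyperbolic planes, by Merlin
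\cite{Mer}. These results do not cover irreducible spaces of higher
rank.

Over a non-archimedean local field, the role of the symmetric space is
played by a {\em Euclidean building}, whose dimension is the rank. In
dimension one the building is a tree, and the problem was solved by
Kapovich and Nagnibeda \cite{KN} for regular graphs and by Lim
\cite{Lim} in general. In higher dimensions, Leuzinger \cite{Leu}
computed the entropy of the standard metric on a Bruhat--Tits building,
and Ledrappier and Lim \cite{LL} expressed it as a topological
pressure. To our knowledge, it has remained open whether the standard
metric minimizes entropy on any thick irreducible Euclidean building of
dimension at least two.

Let $\Delta$ be a locally finite Euclidean building of dimension $n$.
We assume that it is {\em thick}, so that every panel lies in at least
three chambers, and {\em regular}, so that this number depends only on
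the type of the panel. Regularity is automatic unless $\Delta$ has a
tree as a factor \cite[Section 2]{Par}. Let $\Gamma$ be a group of
type-preserving automorphisms acting properly and cocompactly on
$\Delta$. A {\em piecewise Riemannian metric} $g$ consists of a smooth
Riemannian metric on every closed chamber, the metrics agreeing on
common faces. If $g$ is $\Gamma$-invariant, its entropy and covolume
are
$$ h(g)=\lim_{R\to\infty}\frac1R\log\vol_g B(x,R), \qquad
\Vol(g)=\sum_C\frac{\vol_g(C)}{|\Gamma_C|}. $$
Here $C$ runs over representatives of the $\Gamma$-orbits of chambers,
and the limit exists by the argument of Manning \cite{Man}. If $\Delta$
is irreducible, the {\em symmetric metric} $g_0$ is its standard
piecewise flat metric, suitably scaled. In general it is a product of
such metrics, with the scales given in Definition \ref{dfn:sym}. Our
result is the following.

\begin{thm}\label{thm:main}
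  Let $\Delta$ and $\Gamma$ be as above. Every $\Gamma$-invariant
  piecewise Riemannian metric $g$ on $\Delta$ satisfies
  \begin{equation}\label{eq:main}
    h(g)^n\,\Vol(g)\ \ge\ h(g_0)^n\,\Vol(g_0).
  \end{equation}
  Equality holds if and only if a $\Gamma$-equivariant homeomorphism of
  $\Delta$, mapping each cell to itself and smooth on each chamber,
  carries $g$ to a constant multiple of $g_0$.
\end{thm}

There is no curvature assumption on $g$. The building need not come
from an algebraic group, so exotic two-dimensional buildings are
included, as are irreducible lattices in products of trees. The theorem
makes no claim about hyperbolic buildings.

The proof starts from an idea of Parker, Peyerimhoff and Siburg
\cite{PPS}. They showed that, although the length of one closed
billiard trajectory does not single out the regular ideal polygon, the
average over its cyclic relatives does. The reason is that the average
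is both symmetric and strictly convex. Their Appendix A is a Euclidean
instance, in which the square is singled out among rectangles of area
one.

In a building, the straight lines of an apartment fold up to billiard
trajectories in a chamber, and entropy is produced by the directions in
which these lines branch fastest. These directions form one orbit of
the finite Weyl group, which replaces the cyclic group of \cite{PPS}.
An average over this orbit is uniquely minimized by $g_0$ among flat
metrics of given volume. A general metric $g$ is neither flat nor the
same on different chambers, so we also average over a random apartment.
For each direction in the orbit, a weighted Poincar\'e series gives a
function on this apartment with a prescribed mean slope and with
Lipschitz constant arbitrarily close to $h(g)$. Averaging these
functions produces a map to Euclidean space. Its Jacobian is bounded
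above by convexity, while its mean Jacobian is known exactly. Comparing
the two gives \eqref{eq:main}. In the case of equality the maps yield
isometries, and thickness determines the shape of the chambers.

Several tools are adapted from other work. Building Lipschitz maps from
Poincar\'e series goes back to \cite{BCG}. The Jacobian estimate is of
the kind used by Burago and Ivanov \cite{BI} for periodic metrics on
$\mathbb R^n$. The measure on apartments is a version of the
prouniform measures of Bader, Caprace and L\'ecureux \cite{BCL}.

Sections \ref{sec:sym} to \ref{sec:maps} prove the inequality, and
Sections \ref{sec:flat} and \ref{sec:proof} treat equality. Appendix
\ref{app:ex} evaluates the sharp constant in examples and shows that
the theorem fails for Finsler metrics.

\section{The symmetric metric minimizes an average over the Weyl group}
\label{sec:sym}

In this section we define $g_0$ and characterize it among inner
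products. We begin with notation, referring to \cite{AB} for the basic
theory of buildings.

The model apartment is an $n$-dimensional vector space $V$, on which
the affine Weyl group $W_a$ acts with fundamental alcove $A$. The
reflections in the facets of $A$ are denoted by $r_i$, $i\in I$, and
$m_{ij}$ is the order of $r_ir_j$. We place the origin at a special
vertex of $A$. Then $W_a=\Lambda\rtimes W$, where $W$ is the finite
Weyl group and $\Lambda$ is a lattice acting by translations
$t_\lambda$. The decomposition of $W_a$ into irreducible factors gives
$$ V=V_1\oplus\dots\oplus V_p,\qquad A=A_1\times\dots\times A_p,\qquad
\Delta=\Delta_1\times\dots\times\Delta_p, $$
where each $A_k$ is a simplex. Every chamber $C$ of $\Delta$ is a copy
of $A$, and $o_C$ denotes its vertex corresponding to the origin. If
$d$ is the distance defined by $g$, then $h(g)$ is the abscissa of
convergence of the Poincar\'e series
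\begin{equation}\label{eq:poincare}
  \sum_D e^{-s\,d(o_C,o_D)},
\end{equation}
where $D$ runs over all chambers.

Let $\delta$ be the $W_a$-valued distance between chambers, and suppose
that panels of type $i$ lie in $q_i+1$ chambers. If
$\sigma=r_{i_1}\cdots r_{i_l}$ is a reduced word, then for each $C$
there are exactly $q_\sigma=q_{i_1}\cdots q_{i_l}$ chambers $D$ with
$\delta(C,D)=\sigma$. Moreover, $q_i=q_j$ whenever $r_i$ and $r_j$ are
conjugate \cite[Section 2]{Par}. So every wall $H$ of $V$ has a number
$q_H\ge2$ attached to it in a $W_a$-invariant way, and $q_\sigma$ is
the product of the $q_H$ over the walls separating $A$ from $\sigma A$.

The walls form finitely many parallel classes, each periodic under
$\Lambda$. For each class there is a linear form $\alpha$, unique up to
sign, such that the sum of $\log q_H$ over the walls of the class
separating $x$ from $y$ differs from $|\alpha(x-y)|$ by a bounded
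amount. Put $N(v)=\sum_\alpha|\alpha(v)|$, with one term for each
class. This is a $W$-invariant norm, and there is a constant $K$ with
\begin{equation}\label{eq:count}
  |\log q_\sigma-N(\sigma0)|\le K\qquad\text{for all }\sigma\in W_a.
\end{equation}
The kernels of the forms $\alpha$ are the walls through the origin.
Hence $N$ agrees with a linear form $L$ on the Weyl cone containing
$A$. Each of the forms $L_w=L\circ w^{-1}$, $w\in W$, is a signed sum
of the $\alpha$ and agrees with $N$ on one Weyl cone. Therefore
$$ N=\max_{w\in W}L_w. $$
In particular the $L_w$ span $V^*$.

\begin{dfn}\label{dfn:sym}
  Let $\kappa=n/|W|$. The {\em symmetric metric} is given on every
  chamber by the $W$-invariant inner product
  $$ g_0(v,v)=\kappa\sum_{w\in W}L_w(v)^2. $$
\end{dfn}

Norms and volumes on $V$ without a subscript refer to $g_0$. Let
$v_w\in V$ be the vector dual to $L_w$. The definition says that
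\begin{equation}\label{eq:frame}
  v=\kappa\sum_{w\in W}L_w(v)\,v_w\qquad\text{for all }v\in V.
\end{equation}
All the $L_w$ have the same norm, and taking the trace in
\eqref{eq:frame} shows that this norm is one. The next formula is in
essence the one in \cite{Leu}.

\begin{lm}\label{lm:entropy}
  The metric on $\Delta$ defined by a $W$-invariant inner product $b$
  has entropy $|L|_b$. In particular, $h(g_0)=1$.
\end{lm}

\begin{proof}
  Apartments are isometrically embedded for such a metric, so
  $d(o_C,o_D)=|\sigma0|_b$ when $\delta(C,D)=\sigma$. By
  \eqref{eq:count}, the series \eqref{eq:poincare} is comparable to
  $\sum_{\lambda\in\Lambda}\exp(N(\lambda)-s|\lambda|_b)$. Its abscissa
  of convergence is $\max_{|v|_b=1}N(v)=|L|_b$.
\end{proof}

Now let $b$ be an arbitrary inner product on $V$. We write $J(b)$ for
the ratio of the volume forms of $b$ and $g_0$, and $\|T\|_b$ for the
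Hilbert--Schmidt norm of a linear map $T:(V,b)\to(V,g_0)$. The main
result of the section is the following.

\begin{prop}\label{prop:average}
  \begin{itemize}
  \item[(a)] If $\xi_w\in V^*$ and $T(v)=\kappa\sum_w\xi_w(v)v_w$, then
    $$ \|T\|_b^2\le\kappa\sum_{w\in W}|\xi_w|_b^2. $$
  \item[(b)] If $s>0$ and $\|T\|_b^2\le ns^2$, then
    $\det T\le s^nJ(b)$. Equality holds only if $T/s$ is an orientation
    preserving isometry from $(V,b)$ to $(V,g_0)$.
  \item[(c)] Among inner products with $J(b)=1$, the average
    $|W|^{-1}\sum_w|L_w|_b^2$ has minimum value one, attained only at
    $b=g_0$.
  \end{itemize}
\end{prop}

\begin{proof}
  By the Cauchy--Schwarz inequality and Definition \ref{dfn:sym},
  $$ |Tv|^2=\kappa\sum_w\xi_w(v)L_w(Tv)
  \le\Big(\kappa\sum_w\xi_w(v)^2\Big)^{1/2}|Tv|. $$
  So $|Tv|^2\le\kappa\sum_w\xi_w(v)^2$, and summing over a
  $b$-orthonormal basis gives (a).

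  The singular values of $T$ have product $|\det T|/J(b)$, and their
  squares add up to $\|T\|_b^2$. Thus (b) follows from the strict
  concavity of the logarithm.

  For (c), let $s^2$ be the average and take $\xi_w=L_w$. Then $T$ is
  the identity by \eqref{eq:frame}. Parts (a) and (b) give $s\ge1$,
  with equality only if $b=g_0$.
\end{proof}

\section{The space of marked apartments}

We shall apply Proposition \ref{prop:average} at every point of a
randomly chosen apartment. This section constructs the measure used to
make that choice.

A map $\varphi$ from a set of alcoves of $V$ to the chambers of
$\Delta$ is a {\em Weyl isometry} if
$\delta(\varphi(\sigma A),\varphi(\sigma'A))=\sigma^{-1}\sigma'$
throughout its domain. A set of alcoves is {\em convex} if it contains
every minimal gallery between two of its members. The convex hull of a
finite set is finite. We use two standard facts. First, every Weyl
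isometry extends to a Weyl isometry defined on all alcoves
\cite[Theorem 5.73]{AB}. Secondly, its extension to the convex hull of
its domain is unique, because a minimal gallery in $\Delta$ is
determined by its type and its two ends.

\begin{dfn}
  A {\em marked apartment} is a map $\omega:V\to\Delta$ induced by a
  Weyl isometry defined on all alcoves. The set of marked apartments is
  denoted by $\Omega$, and $\Omega_C=\{\omega\mid\omega(A)=C\}$.
\end{dfn}

Each $\Omega_C$ is an inverse limit of finite sets. The group $\Gamma$
acts on $\Omega$ by postcomposition, and $W_a$ acts by precomposition.

\begin{prop}\label{prop:measure}
  There is a Borel measure $\mu$ on $\Omega$, invariant under $\Gamma$
  and $W_a$, with the following properties.
  \begin{itemize}
  \item[(a)] Each $\Omega_C$ has measure one. If $\delta(C,D)=\sigma$,
    then the set of $\omega\in\Omega_C$ with $\omega(\sigma A)=D$ has
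    measure $1/q_\sigma$.
  \item[(b)] The marked apartments extending a given Weyl isometry of a
    finite convex set form a set of positive measure.
  \end{itemize}
\end{prop}

The proof rests on a counting lemma.

\begin{lm}\label{lm:extend}
  Let $Y\subset Y'$ be nonempty finite convex sets of alcoves. Then all
  Weyl isometries of $Y$ have the same finite positive number $k(Y,Y')$
  of extensions to $Y'$.
\end{lm}

\begin{proof}
  If $Y\ne Y'$, choose alcoves $y\in Y$ and $z\in Y'\setminus Y$ with a
  common panel, say of type $i$. By induction we may assume that $Y'$
  is the convex hull of $Y\cup\{z\}$. Every $y'\in Y$ is farther from
  $z$ than from $y$, since otherwise $z$ would lie on a minimal gallery
  from $y'$ to $y$. Let $\varphi$ be a Weyl isometry of $Y$, and let
  $D$ be any of the $q_i$ other chambers on the panel of type $i$ of
  $\varphi(y)$. The building axioms then give
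  $\delta(\varphi(y'),D)=\delta(\varphi(y'),\varphi(y))\,r_i$ for all
  $y'\in Y$. So $\varphi$ has exactly $q_i$ extensions to $Y\cup\{z\}$,
  and each extends uniquely to $Y'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:measure}]
  For $y\in Y$ put $m(Y)=k(\{y\},Y)$. If $y,y'\in Y$ share a panel of
  type $i$, then $k(\{y\},Y)=q_i\,k(\{y,y'\},Y)=k(\{y'\},Y)$. Hence
  $m(Y)$ does not depend on $y$. Give the set of extensions of any Weyl
  isometry of $Y$ the measure $1/m(Y)$. These values are consistent,
  because $m(Y')=m(Y)k(Y,Y')$, so they define a measure $\mu$
  satisfying (b). It is clearly $\Gamma$-invariant, and it is
  $W_a$-invariant since $m(\sigma Y)=m(Y)$.

  Finally, let $Y$ be the convex hull of $\{A,\sigma A\}$. The Weyl
  isometries of $Y$ sending $A$ to $C$ correspond bijectively to the
  chambers $D$ with $\delta(C,D)=\sigma$. So $m(Y)=q_\sigma$, which
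  gives (a).
\end{proof}

Let $M=\sum_C|\Gamma_C|^{-1}$, where $C$ runs over orbit
representatives. For a $\Gamma$-invariant function $\psi$ on $\Omega$
define
$$ \E\psi=\frac1M\sum_C\frac1{|\Gamma_C|}\int_{\Omega_C}\psi\,d\mu. $$
This is the expectation for a probability measure on
$\Gamma\backslash\Omega$, and all $L^2$-norms below refer to it. By
unfolding, $\E\psi=M^{-1}\int\chi\psi\,d\mu$ for every measurable
$\chi\ge0$ with $\sum_{\gamma\in\Gamma}\chi(\gamma\omega)=1$. The class
of such $\chi$ is preserved by $W_a$, so $\E$ is $W_a$-invariant.

\begin{dfn}
  A measurable function $\psi$ on $\Omega\times V$ is {\em stationary}
  if it is $\Gamma$-invariant and
  $\psi(\omega,x+\lambda)=\psi(\omega t_\lambda,x)$ for all
  $\lambda\in\Lambda$. Its {\em mean} is
  $$ \langle\psi\rangle=\E\Big(\frac1{\vol(P)}\int_P\psi(\omega,x)\,dx\Big), $$
  where $P=\bigcup_{w\in W}wA$ is a fundamental domain for $\Lambda$.
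\end{dfn}

From now on we fix a $\Gamma$-invariant piecewise Riemannian metric
$g$. By cocompactness, the metrics $\omega^*g$ on $V$ are uniformly
comparable to $g_0$. The function $J(\omega,x)=J((\omega^*g)_x)$,
defined off the walls, is stationary. For every $\sigma\in W_a$ we have
$\E\vol_g(\omega(\sigma A))=\Vol(g)/M$, and $\Vol(g_0)=M\vol(A)$.
Therefore
\begin{equation}\label{eq:meanvol}
  \langle J\rangle=\frac{\Vol(g)}{\Vol(g_0)}.
\end{equation}

\section{Poincar\'e series and maps of apartments}
\label{sec:maps}

We now turn the convergence of the Poincar\'e series into a lower bound
for $\langle J\rangle$. The link is provided by the following class of
maps.

\begin{dfn}
  A map $F:\Omega\times V\to V$, defined for almost every $\omega$, is
  {\em admissible} if $F(\omega,x)-x$ is stationary, $F(\cdot,0)$ is
  square integrable, and the maps $F(\omega,\cdot)$ are Lipschitz with
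  a common constant.
\end{dfn}

Convex combinations of admissible maps are admissible. We write $DF$
for the derivative in $x$, which exists almost everywhere and is
stationary. Its Hilbert--Schmidt norm with respect to $(\omega^*g)_x$
and $g_0$ is denoted by $\|DF\|$.

\begin{prop}\label{prop:maps}
  For every $s>h(g)$ there is an admissible map $F_s$ with
  $\|DF_s\|^2\le ns^2$ almost everywhere.
\end{prop}

\begin{proof}
  For $w\in W$ put
  $$ f_w(\omega,x)=\log\sum_{\lambda\in\Lambda}
  \exp\big(L_w(\lambda)-s\,d(\omega(x),\omega(\lambda))\big). $$
  If $\omega(A)=C$ and $\omega(t_\lambda A)=D$, then $\omega(0)=o_C$
  and $\omega(\lambda)=o_D$. Using Proposition \ref{prop:measure}(a),
  and then $L_w\le N$ and \eqref{eq:count}, we obtain
  \begin{align*}
    \int_{\Omega_C}e^{f_w(\omega,0)}\,d\mu
    &=\sum_{\lambda\in\Lambda}\frac{e^{L_w(\lambda)}}{q_{t_\lambda}}
      \sum_{D:\ \delta(C,D)=t_\lambda}e^{-s\,d(o_C,o_D)}\\
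    &\le e^K\sum_De^{-s\,d(o_C,o_D)}<\infty.
  \end{align*}
  The term $\lambda=0$ shows that $f_w(\omega,0)\ge0$. Hence
  $f_w(\cdot,0)$ is finite almost everywhere and square integrable.

  Whenever $f_w(\omega,0)$ is finite, the triangle inequality shows
  that $f_w(\omega,\cdot)$ is finite everywhere and satisfies
  $$ |f_w(\omega,x)-f_w(\omega,y)|\le s\,d(\omega(x),\omega(y)). $$
  Thus $f_w(\omega,\cdot)$ is Lipschitz, uniformly in $\omega$, and
  $|df_w|_{\omega^*g}\le s$ almost everywhere. Shifting the summation
  index gives
  $f_w(\omega,x+\lambda)=L_w(\lambda)+f_w(\omega t_\lambda,x)$.

  Now average over the Weyl group:
  $$ F_s(\omega,x)=\kappa\sum_{w\in W}f_w(\omega,x)\,v_w. $$
  By \eqref{eq:frame} we have
  $F_s(\omega,x+\lambda)=\lambda+F_s(\omega t_\lambda,x)$, so $F_s$ is
  admissible. Proposition \ref{prop:average}(a), with $\xi_w=df_w$,
  gives the bound on $DF_s$.
\end{proof}

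\begin{lm}\label{lm:jacobian}
  Every admissible map satisfies $\langle\det DF\rangle=1$.
\end{lm}

\begin{proof}
  In orthonormal coordinates on $V$, consider the $(n-1)$-form
  $$ \beta=\sum_{a=1}^n(-1)^{a-1}(F^a-x^a)\,
  dF^1\wedge\dots\wedge dF^{a-1}\wedge dx^{a+1}\wedge\dots\wedge dx^n. $$
  For smooth $F$ a telescoping sum gives $d\beta=(\det DF-1)\,dx$. By
  mollification, the same identity holds in the sense of distributions
  for Lipschitz $F$. The coefficients of $\beta$ are stationary and are
  bounded by a constant times $|F(\omega,0)|+|x|$. So $\E\beta$ is an
  integrable form on the torus $V/\Lambda$, with distributional
  derivative $\E(\det DF-1)\,dx$. The integral of this derivative over
  the torus is zero.
\end{proof}

\begin{cor}\label{cor:ineq}
  We have $h(g)^n\Vol(g)\ge\Vol(g_0)$.
\end{cor}

\begin{proof}
  Let $s>h(g)$. Lemma \ref{lm:jacobian} and Propositions
  \ref{prop:maps} and \ref{prop:average}(b) give
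  $$ 1=\langle\det DF_s\rangle\le s^n\langle J\rangle. $$
  Now use \eqref{eq:meanvol} and let $s$ decrease to $h(g)$.
\end{proof}

\section{Minimizing metrics have Euclidean chambers}
\label{sec:flat}

Suppose that equality holds in Corollary \ref{cor:ineq}. After
rescaling $g$, we may assume throughout this section that
\begin{equation}\label{eq:normal}
  h(g)=1\qquad\text{and}\qquad\Vol(g)=\Vol(g_0).
\end{equation}
We shall determine $g$ up to the scale of each factor and the edge
lengths in the tree factors.

\begin{prop}\label{prop:product}
  There is a $\Gamma$-equivariant homeomorphism of $\Delta$, mapping
  each cell to itself and smooth on each chamber, which carries $g$ to
  a product of metrics on the factors $\Delta_k$. If $\dim V_k\ge2$,
  the metric on $\Delta_k$ is a constant multiple of $g_0|_{V_k}$. If
  $\Delta_k$ is a tree, it is a constant multiple of $g_0|_{V_k}$ on
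  each edge.
\end{prop}

The first step is to pass to the limit in the maps $F_s$.

\begin{lm}\label{lm:develop}
  For almost every $\omega$ there is a Lipschitz map $G_\omega:V\to V$
  such that
  \begin{itemize}
  \item[(a)] on each closed alcove, $G_\omega$ is smooth and its
    derivative is an orientation preserving isometry from $\omega^*g$
    to $g_0$;
  \item[(b)] almost every point of $V$ has exactly one preimage under
    $G_\omega$.
  \end{itemize}
\end{lm}

\begin{proof}
  Let $s_j$ decrease to one. The derivatives $DF_{s_j}$ are uniformly
  bounded, so a subsequence converges weakly in
  $L^2((\Gamma\backslash\Omega)\times P)$. By Mazur's lemma, after
  passing to a further subsequence, there are convex combinations $G_j$
  of the maps $F_{s_l}$, $l\ge j$, whose derivatives converge almost
  everywhere. By stationarity they converge almost everywhere on
  $\Omega\times V$, to a stationary limit $\Theta$.

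  The norm is convex, so $\|\Theta\|^2\le n$. Proposition
  \ref{prop:average}(b) then gives $\det\Theta\le J$. On the other
  hand, the $G_j$ are admissible. Lemma \ref{lm:jacobian} and bounded
  convergence therefore give
  $\langle\det\Theta\rangle=1=\langle J\rangle$. Hence $\det\Theta=J$
  almost everywhere, and $\Theta$ is almost everywhere an orientation
  preserving isometry.

  The maps $G_j(\omega,\cdot)-G_j(\omega,0)$ are uniformly Lipschitz.
  For almost every $\omega$, they converge locally uniformly to a map
  $G_\omega$ with derivative $\Theta(\omega,\cdot)$.

  We prove (a) by the usual argument for Liouville's theorem (compare
  \cite{FJM}). Write $G=G_\omega$. The forms $dG^1,\dots,dG^n$ are
  almost everywhere a positive orthonormal coframe for $\omega^*g$.
  Hence
  $$ *dG^a=(-1)^{a-1}\,dG^1\wedge\dots\wedge\widehat{dG^a}\wedge\dots\wedge dG^n, $$
  and the right hand side is closed in the sense of distributions. So
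  $G^a$ is weakly harmonic, and thus smooth, in each open alcove. There
  $G$ is a local isometry, so $\nabla dG^a=0$. The Christoffel symbols
  of $\omega^*g$ are smooth on the closed alcove, and this equation
  bounds all derivatives of $G$ by induction. Thus $G$ is smooth up to
  the boundary of the alcove.

  For (b), we show that $G_\omega$ is close to the identity on a
  sequence of large scales. For $\lambda\in\Lambda$ put
  $$ c(\omega,\lambda)=G_\omega(\lambda)-\lambda,\qquad
  c_j(\omega,\lambda)=G_j(\omega t_\lambda,0)-G_j(\omega,0). $$
  Since $G_j(\omega t_\lambda,0)=G_j(\omega,\lambda)-\lambda$, bounded
  convergence gives $c_j(\cdot,\lambda)\to c(\cdot,\lambda)$ in $L^2$.
  Each $c_j$, and hence $c$, satisfies the cocycle identity
  $c(\omega,\lambda+\lambda')=c(\omega,\lambda)+c(\omega
  t_\lambda,\lambda')$. For positive integers $R$ it follows that
  $$ \|c(\cdot,R\lambda)\|_{L^2}\le
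  R\,\|c(\cdot,\lambda)-c_j(\cdot,\lambda)\|_{L^2}
  +2\,\|G_j(\cdot,0)\|_{L^2}. $$
  As $j$ is arbitrary, the left hand side is $o(R)$. Let $R$ run
  through the factorials. Then $G_\omega(Rv)/R\to v$ in $L^2$ for every
  $v\in\Lambda\otimes\mathbb Q$. Along a diagonal subsequence, the
  convergence holds for almost every $\omega$ and all such $v$ at once.
  By the Lipschitz bound it is then locally uniform in $v\in V$.

  Fix such an $\omega$ and a point $y\in V$. For all large $R$ in the
  subsequence, the straight homotopy from $G_\omega$ to the identity
  avoids $y$ on the sphere of radius $R$. So $G_\omega$ has degree one
  over $y$ on the ball of radius $R$. For a Lipschitz map and almost
  every $y$, the degree is the sum of the signs of the Jacobian at the
  preimages of $y$ \cite[Chapter 5]{FG}. All these signs are positive,
  and (b) follows.
\end{proof}

Call $\omega$ {\em good} if the conclusion of Lemma \ref{lm:develop}
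holds for it. By Proposition \ref{prop:measure}(b), every Weyl isometry
of a finite convex set extends to a good marked apartment. Thickness
now allows us to compare several good apartments through the same face.

\begin{lm}\label{lm:shape}
  Let $n\ge2$. Every chamber, with the metric $g$, is isometric to a
  convex Euclidean polytope, with panels corresponding to facets. If
  $i\ne j$ and $m_{ij}<\infty$, the dihedral angle between the facets
  of types $i$ and $j$ is $\pi/m_{ij}$.
\end{lm}

\begin{proof}
  Two distinct chambers $C,C'$ with a common panel lie in a good
  apartment. The map $G_\omega$ is continuous across the panel and
  preserves orientation on both sides. So it sends the two inward unit
  normals to opposite vectors. The second fundamental forms of the
  panel in $C$ and in $C'$, taken with respect to the inward normals,
  therefore add up to zero. Applying this to the three pairs formed by
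  three chambers on the panel, we see that all these forms vanish. Thus
  $G_\omega$ maps each panel into a hyperplane.

  It follows that each point of a closed chamber has a neighbourhood in
  the chamber which $G_\omega$ maps isometrically onto a convex set.
  Shortest paths in the chamber are therefore mapped to straight
  segments. Hence $G_\omega$ preserves distances within the chamber and
  has a convex polytope as its image.

  Now fix a face of codimension two and type $\{i,j\}$, and write
  $m=m_{ij}$. The chambers containing it are the edges of a thick
  generalized $m$-gon. Give each edge a length equal to the dihedral
  angle of its chamber. Any cycle of $2m$ edges lies in a good
  apartment, because the $2m$ alcoves around a face form a convex set.
  The map $G_\omega$ places the corresponding wedges one after another
  around a subspace of codimension two. So the cycle has length
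  $2\pi l$ for a positive integer $l$, and Lemma \ref{lm:develop}(b)
  forces $l=1$.

  A path of $m$ edges without backtracking joins two opposite vertices.
  By thickness, these are joined by at least three such paths, any two
  of which form a cycle of $2m$ edges. Hence every such path has length
  $\pi$. Let $e,e'$ be distinct edges with a common vertex. Choose a
  path of $m-1$ edges without backtracking that leaves this vertex
  along a third edge. Adding either $e$ or $e'$ gives a path of length
  $\pi$, so $e$ and $e'$ have equal length. By connectedness, all edges
  have the same length, which must be $\pi/m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:product}]
  If $n=1$, it suffices to parametrize each edge proportionally to arc
  length. Let $n\ge2$, and let $\nu_i$, $i\in I$, be the inward unit
  normals of the polytope given by Lemma \ref{lm:shape} for a chamber
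  $C$. Their inner products are the same as for $A$ whenever
  $m_{ij}<\infty$. If $m_{ij}=\infty$, then $i$ and $j$ are the two
  types of a tree factor. In this case $\nu_i$ and $\nu_j$ are
  orthogonal to all the other normals, among which $n-1$ are linearly
  independent, so $\nu_j=-\nu_i$. After an orthogonal transformation,
  the polytope therefore has the same normals as $A$. It is thus a
  translate of
  $$ a_1(C)A_1\times\dots\times a_p(C)A_p $$
  for certain numbers $a_k(C)>0$.

  Map $C$ isometrically onto this polytope, and then back to $C$ by the
  type-preserving affine map. On any face, the composite fixes the
  vertices and takes the affine structure of the flat metric $g$ to the
  standard one. These two properties determine it. So the maps agree on
  common faces and define a $\Gamma$-equivariant homeomorphism. It
  carries $g$ to the metric which equals $a_k(C)^2g_0$ on the $k$-th
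  factor of $C$, with the factors orthogonal.

  Suppose that $C$ and $C'$ share a panel whose type belongs to the
  $k$-th factor. Comparing the metrics on this panel gives
  $a_l(C)=a_l(C')$ for $l\ne k$, and also for $l=k$ if $\dim V_k\ge2$.
  Hence $a_k(C)$ depends only on the projection of $C$ to $\Delta_k$,
  and it is constant unless $\Delta_k$ is a tree.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

Inequality \eqref{eq:main} follows from Lemma \ref{lm:entropy} and
Corollary \ref{cor:ineq}. Its left hand side is unchanged by rescaling
and by equivariant isometries, so the metrics named in the theorem give
equality.

Conversely, suppose that $g$ gives equality. We may assume that $g$
satisfies \eqref{eq:normal} and is a product metric as in Proposition
\ref{prop:product}. We first deal with the tree factors. For a finite
graph, the next lemma is contained in \cite{Lim}. We give a proof
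because the action of $\Gamma$ on a factor need not be proper.

\begin{lm}\label{lm:tree}
  If a factor $T$ of $\Delta$ is a tree, then all its edges have the
  same length.
\end{lm}

\begin{proof}
  Let $q+1$ and $q'+1$ be the two valences of $T$, let $\tau(e)$ be the
  length of the edge $e$, and let $h_T>0$ be the entropy of $T$. Giving
  every edge the length
  $$ \tau_0=\frac{\log(qq')}{2h_T} $$
  produces a tree with the same entropy. The squared entropy of a
  product metric is the sum of the squared entropies of its factors. So
  replacing $\tau$ by $\tau_0$ does not change $h(g)$. By Corollary
  \ref{cor:ineq}, it cannot decrease $\Vol(g)$.

  For a $\Gamma$-invariant function $\psi$ on the oriented edges of
  $T$, define an average $[\psi]$ as follows. Choose an orbit
  representative $C$ with probability proportional to
  $v(C)/|\Gamma_C|$, where $v(C)$ is the product of the volumes of the
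  factors of $C$ other than its edge in $T$. Then evaluate $\psi$ on
  that edge, using each orientation with probability $1/2$. The
  previous paragraph says that $[\tau]\le\tau_0$.

  Write $e\to f$ if $f$ continues $e$ without backtracking, and let
  $q(e)\in\{q,q'\}$ be the number of such $f$. The expectation $\E$ is
  invariant under the two reflections $r_i$ belonging to $T$, and
  $v(C)$ does not change across panels of these types. Together with
  Proposition \ref{prop:measure}(a), this gives
  \begin{equation}\label{eq:stationary}
    \Big[\frac1{q(e)}\sum_{e\to f}\psi(f)\Big]=[\psi].
  \end{equation}

  For $s>h_T$, let $u_s(e)$ be the sum of $\exp(-s\cdot\text{length})$
  over all finite paths without backtracking that begin with $e$. This
  function is finite and $\Gamma$-invariant, and
  \begin{equation}\label{eq:recursion}
    u_s(e)=\exp(-s\tau(e))\Big(1+\sum_{e\to f}u_s(f)\Big).
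  \end{equation}
  By concavity of the logarithm, the quantity
  $$ D_s(e)=\log\frac{1+\sum_{e\to f}u_s(f)}{q(e)}
  -\frac1{q(e)}\sum_{e\to f}\log u_s(f) $$
  is nonnegative. Take logarithms in \eqref{eq:recursion} and average.
  Using \eqref{eq:stationary} and $[\log q(e)]=h_T\tau_0$, we get
  $$ [D_s]=s[\tau]-h_T\tau_0\le(s-h_T)\tau_0. $$
  There are finitely many orbits of oriented edges, each of positive
  weight. So $D_s(e)\to0$ for every $e$ as $s$ decreases to $h_T$.

  By strict concavity, it follows that
  $$ \frac{1+\sum_{e\to f}u_s(f)}{q(e)\,u_s(f')}\longrightarrow1
  \qquad\text{whenever }e\to f'. $$
  Any two edges leaving a vertex continue a common third edge, by
  thickness. Hence the ratio of their values of $u_s$ tends to one. The
  reverse $\bar e$ of $e$ leaves the terminal vertex of $e$, so
  \eqref{eq:recursion} yields
  $$ \frac{u_s(e)}{u_s(\bar e)}\longrightarrow q(e)\exp(-h_T\tau(e)). $$
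  Multiplying by the same relation for $\bar e$ gives
  $qq'\exp(-2h_T\tau(e))=1$, that is, $\tau(e)=\tau_0$.
\end{proof}

By Proposition \ref{prop:product} and Lemma \ref{lm:tree}, the metric
$g$ is now given on all chambers by a single $W$-invariant inner
product $b$. From \eqref{eq:normal} and Lemma \ref{lm:entropy} we have
$J(b)=1$ and $|L_w|_b=1$ for every $w\in W$. So $b$ minimizes the
average in Proposition \ref{prop:average}(c). That minimizer is unique,
and therefore $b=g_0$. \qed

\appendix

\section{Sharp constants and Finsler metrics}
\label{app:ex}

We evaluate the right hand side of \eqref{eq:main} in two cases. Recall
that $M$ is the number of chambers of $\Gamma\backslash\Delta$, each
weighted by the inverse order of its stabilizer.

Let $\Delta$ be a product of two regular trees of valences $q+1$ and
$q'+1$, and take the unit square as $A$. Then
$N(v)=|v_1|\log q+|v_2|\log q'$, and
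$$ g_0=2(\log q)^2\,dv_1^2+2(\log q')^2\,dv_2^2. $$
The theorem becomes
$$ h(g)^2\,\Vol(g)\ge2M\log q\,\log q'. $$
When $q=q'$, the optimal chamber is a square, like the optimal billiard
table in \cite[Appendix A]{PPS}.

Next, let $\Delta$ be the building of $\mathrm{PGL}_{n+1}$ over a local
field whose residue field has $q$ elements. Take
$V=\{v\in\mathbb R^{n+1}\mid\sum v_i=0\}$, with walls
$v_i-v_j\in\mathbb Z$. Then
$$ N(v)=\log q\sum_{i<j}|v_i-v_j|,\qquad
L(v)=\log q\sum_{i=1}^{n+1}(n+2-2i)\,v_i. $$
For the usual inner product, $L$ has squared norm
$(\log q)^2\,n(n+1)(n+2)/3$, and the alcove has volume
$\sqrt{n+1}/(n+1)!$. By Lemma \ref{lm:entropy}, the sharp inequality is
$$ h(g)^n\,\Vol(g)\ge M\,\frac{\sqrt{n+1}}{(n+1)!}
\left(\frac{n(n+1)(n+2)}3\right)^{n/2}(\log q)^n. $$

Finally, the restriction to Riemannian metrics cannot be dropped when
$n\ge2$. Give every chamber the Finsler metric defined by the norm $N$.
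Retractions onto apartments do not increase lengths, so
$d(o_C,o_D)=N(\sigma0)$ when $\delta(C,D)=\sigma$. By \eqref{eq:count},
this metric has entropy one, as $g_0$ does. Its Hausdorff volume is
that of $g_0$ multiplied by
$$ \frac{\vol\{v\mid |v|\le1\}}{\vol\{v\mid N(v)\le1\}}. $$
The set in the denominator is a polytope circumscribed about the unit
ball, so this ratio is less than one. For type $\widetilde A_2$ it
equals $\pi/(2\sqrt3)$. Verovic \cite{Ver} found the corresponding
phenomenon for symmetric spaces of higher rank.

\end{document}
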